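\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,framed}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\poly}{\mathrm{poly}}

\title{Automated Dynamic Mechanism Design with Many Agents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A principal faces $n$ independent agents over $T$ periods. Each agent has a private state that evolves in response to what she receives, and participation must be individually rational ex post. Existing algorithms for optimal or near-optimal revenue take time exponential in $n$. For static problems this dependence was removed in 2012, and we remove it for dynamic ones.

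For every fixed horizon, we give a fully polynomial randomized approximation scheme whenever the joint outcomes available in a period can be listed. This covers sequential auctions in which each bidder's values are arbitrarily correlated over time. The revenue guarantee is multiplicative and the mechanism is exactly incentive compatible. The scheme follows from an approximation-preserving reduction from dynamic mechanism design to planning without incentives. We also show that both the approximation and the restriction on the horizon are needed. Optimal sequential auctions can be computed exactly for two periods, but the optimal revenue is $\mathsf{\#P}$-hard to compute for three, and $\mathsf{NP}$-hard to approximate within some constant for unbounded horizons. For unbounded horizons we give a polynomial-time $O(\log T/\log\log T)$-approximation.
\end{abstract}

\section{Introduction}

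A newspaper sells its front-page advertising slot for Monday, Tuesday and Wednesday. Hundreds of advertisers are interested. Each of them learns a little more every morning about what the slots are worth to her, and none will pay more in total than the value of what she ends up with. The newspaper can earn more than it would from three separate auctions by letting later offers depend on earlier bids. However, the number of bid profiles is already astronomical on Monday.

For a single day there is a standard remedy. One records only the probability with which each advertiser wins given her own bid, and uses Border's theorem \cite{border91,border07} to check that these probabilities are consistent with there being one slot. It is tempting to do this once per day. To see what goes wrong, suppose a large sponsor will take either Monday and Tuesday, or else Wednesday, with equal probability. A small client learns on Tuesday morning whether her values for the last two days are $(1,2)$ or $(2,1)$, again with equal probability. Whichever of those two slots is free is worth $3/2$ to her in expectation, and the newspaper can collect all of it. Now suppose she also gets Monday's slot whenever it is free. Monday's outcome then tells her which later slot is on offer, and the revenue from that slot falls to $1$.

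So an allocation is also a message about the competition, and incentives depend on how allocations are correlated across days. Daily winning probabilities do not record this. The linear programs known for dynamic mechanisms have variables for whole histories, and are efficient for one agent \cite{zc} or a constant number of agents \cite{pppr}. This leaves open the following question:

\begin{framed}
\centering\em Can near-optimal dynamic mechanisms be computed in time polynomial in the number of agents?
\end{framed}

\subsection{Our Results}

We consider independent agents who observe their own states, outcomes and payments. We require Bayesian incentive compatibility and ex-post individual rationality. Section~\ref{sec:general} contains the main results.
\begin{itemize}
\item {\bf Approximation scheme}: for every fixed horizon, a mechanism with a $(1-\eps)$ fraction of the optimal revenue can be computed in randomized time polynomial in the number of agents, the input size, the number of joint outcomes per period, and $1/\eps$. The incentive and participation constraints hold exactly, and the range of the values is unrestricted.
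\item {\bf Reduction to planning}: under any downward-closed feasibility constraint, an $\alpha$-approximation for planning without incentives gives a $(1-\eps)\alpha$-approximation for revenue. The overhead is polynomial in the sum, rather than the product, of the agents' numbers of histories.
\item {\bf Inapproximability}: for unbounded horizons there is no polynomial-time approximation scheme unless $\mathsf{P}=\mathsf{NP}$. This holds even with one item per period and two possible value sequences per bidder.
\end{itemize}
As far as we know, no earlier approximation scheme ran in time subexponential in the number of agents, even for selling three items in sequence with general correlation over time.

Our starting point is the single-agent linear program of Zhang and Conitzer \cite{zc}. They make dynamic incentive constraints linear by scaling payments and onward utilities by the flow into each history, and they keep impossible histories in the program by giving them phantom probability. We use the first idea to describe a large mechanism as seen by one agent. We use the second to make a planner attend to histories that matter for incentives but almost never occur. The planner matches the desired flows only approximately. We cancel the error by occasionally serving one agent alone, with a policy that has the opposite error.

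Section~\ref{sec:long} treats sequential auctions with long horizons. We obtain an $O(\log T/\log\log T)$-approximation in polynomial time, and a ratio tending to $1$ when many units are sold per period. Section~\ref{sec:exact} locates the limit of exact computation: one-item sequential auctions can be solved in polynomial time for two periods and are $\mathsf{\#P}$-hard for three. In particular, Border's theorem has no tractable exact extension to three periods unless $\mathsf{P}=\mathsf{P}^{\mathsf{\#P}}$.

\subsection{Further Related Work}

\paragraph{Dynamic auctions.}
The closest work is that of Papadimitriou, Pierrakos, Psomas and Rubinstein \cite{pppr}. They allow correlation over time and compute optimal randomized auctions, under several notions of incentive compatibility, for a constant number of bidders. For values independent over time, Ashlagi et al.\ \cite{adh} and Mirrokni et al.\ \cite{mptz19} give dynamic programs whose dimension grows with the number of bidders. For many bidders, a $5$-approximation to the best auction under a stronger incentive notion is known when values are independent over time \cite{mptz20}. A $4$-approximation is known for identical bidders under a monotone hazard rate assumption \cite{lp}. We make neither distributional assumption.

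\paragraph{Static mechanisms with many agents.}
Alaei et al.\ \cite{afhhm} and Cai, Daskalakis and Weinberg \cite{cdw12a} made Border's theorem algorithmic. The latter authors then reduced revenue maximization to welfare maximization \cite{cdw12b,cdw13}, with additive errors in revenue and incentives; see also \cite{bgm}. Our reduction follows their outline of optimizing over what individual agents see and testing feasibility with an algorithm that ignores incentives. Bernoulli factories were brought into mechanism design by Dughmi et al.\ \cite{dhkn}, and used for exact incentives in static revenue problems in \cite{covz,bmmp}. Gopalan et al.\ \cite{gnr} introduced the use of counting hardness to rule out extensions of Border's theorem.

\paragraph{Mediators and planning.}
Our flows are realization plans in the sense of the sequence form \cite{kms}. Zhang and Sandholm \cite{zs} compute optimal mediated equilibria in extensive-form games, and \cite{zetal} reformulates that problem as a zero-sum game. Their running-time guarantees are in terms of the full game tree, which here has size exponential in $n$. Our planner combines sparse sampling \cite{kmn} with multilevel Monte Carlo \cite{giles}, as has been done for nested expectations \cite{sw}.

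\section{Preliminaries}

\paragraph{Environments.}
There are $n$ agents, $T$ periods, a finite state space $\cS$, and a finite outcome space $\cA$ containing a null outcome $\bot$. Agent $i$ starts in a state drawn from $P_{i,0}$. If she receives $a$ in state $s$ in period $t$, she gains $v_{i,t}(s,a)\ge0$, where $v_{i,t}(s,\bot)=0$, and moves to $s'$ with probability $P_{i,t}(s,a,s')$. Different agents' transitions use independent randomness. These data are rational, and $L$ is their total encoding length.

The $n\times T$ matrix of outcomes must lie in a nonempty family $\cF$ that is closed under replacing entries by $\bot$. Let $\cF_i$ be the set of $i$-th rows of its members. The environment has {\em width} $D\ge2$ if, after any feasible past, at most $D$ joint outcomes are feasible in the next period and they can be listed in time $\poly(L,D)$.

\paragraph{Histories.}
For $h=(s_1,a_1,\dots,s_t,a_t)$, let
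\[
P_i(h)=P_{i,0}(s_1)\prod_{j<t}P_{i,j}(s_j,a_j,s_{j+1}),\qquad V_i(h)=\sum_{j\le t}v_{i,j}(s_j,a_j),\qquad |h|=t.
\]
Let $\cH_i$ consist of the empty history and all $h$ with $P_i(h)>0$ whose outcomes form a prefix of a row in $\cF_i$. Let $\cZ_i$ be its members of length $T$, and let $N=\sum_i|\cH_i|$. We write $\cS(h)$ and $\cA(h)$ for the states and outcomes that can follow $h$, and $h+(s,a)$ for the extended history.

\paragraph{Mechanisms.}
In each period, an agent with reported history $h$ reports a state in $\cS(h)$. (Any other report can be replaced by a default.) A {\em policy} chooses a feasible joint outcome, possibly at random, from everything reported and chosen so far. A {\em mechanism} is a policy together with payments, which may be negative. An agent observes only her own states, outcomes and payments. Her utility is her total value minus her total payment.

A mechanism is {\em incentive compatible} (IC) if no adaptive reporting strategy gives an agent more expected utility than the truth, when the others are truthful. It is {\em individually rational} (IR) if truthful play gives every agent nonnegative utility with probability $1$. Let $\OPT$ be the supremum of expected revenue over IC and IR mechanisms. By the revelation principle \cite{myerson86}, richer communication does not raise this benchmark.

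\paragraph{Sequential auctions.}
In a {\em $k$-unit sequential auction}, $\cA=\{\mathrm{win},\bot\}$, at most $k$ bidders win in each period, and states evolve independently of outcomes. The input lists each bidder's possible {\em trajectories} (sequences of signals and values) with their probabilities. Her state is the prefix $h$ seen so far, and $v(h)$ is her current value for winning. The width is at most $(n+1)^k$.

\paragraph{Planners.}
In a {\em planning problem} over $\cF$ and the sets $\cH_i$, the principal sees the states. The agents evolve independently, with explicitly given transition probabilities that may depend on their own histories. The principal finally collects $\sum_iR_i(z_i)\in[-1,1]$, for given functions $R_i:\cZ_i\to\mathbb{R}$. The {\em gain} of a policy is its expected reward minus that of always choosing $\bot$. An {\em $\alpha$-planner}, for a fixed rational $\alpha\in(0,1]$, is a randomized algorithm that takes such a problem and $\delta>0$, and acts as a policy with gain at least $\alpha$ times the optimal gain, minus $\delta$.

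\section{Computation of Near-Optimal Mechanisms: the General Case}
\label{sec:general}

All proofs are in the appendices.

\subsection{Hardness for Long Horizons}

The long-horizon hardness result of \cite{zc} concerns one agent whose state is controlled by the principal. With many agents, hardness appears already in auctions, where the principal controls no states. The reason is the one in our opening example: the seller wants to sell spare items while informing as few bidders as possible.

\begin{theorem}\label{thm:apx}
There is a constant $\eps_0>0$ such that approximating $\OPT$ within a factor of $1-\eps_0$ is $\mathsf{NP}$-hard for one-unit sequential auctions, even when every bidder has two trajectories.
\end{theorem}

\subsection{Algorithm for Short Horizons}

\paragraph{Flows.}
Fix a policy. For $h\in\cH_i$, let $x_i(h)$ be the probability that agent $i$ receives the outcomes in $h$ when she makes the reports in $h$ and the others are truthful. We call $x_i$ her {\em flow}. It satisfies constraint \eqref{eq:flow} in Figure~\ref{fig:lp}. Conversely, any solution of \eqref{eq:flow} can be realized by serving agent $i$ alone, choosing $a$ after history $h$ and report $r$ with probability $x_i(h+(r,a))/x_i(h)$.

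Let $\cQ$ be the set of flow profiles of policies. It is the convex hull of the profiles of the finitely many deterministic policies. Inner products and Euclidean norms of profiles are taken over the coordinates $(i,z)$ with $z\in\cZ_i$.

\begin{figure}[t]
\begin{framed}
\noindent{\bf Flow constraints}, for $|h|<T$ and $r\in\cS(h)$:
\begin{equation}\label{eq:flow}
x\ge0,\qquad x(\emptyset)=1,\qquad \sum_{a\in\cA(h)}x(h+(r,a))=x(h).
\end{equation}
{\bf IC constraints}, for $t=|h|+1\le T$, $s\in\cS$ and $r\in\cS(h)$, writing $h_a=h+(r,a)$:
\begin{equation}\label{eq:ic1}
u(h,s)\ge\sum_{a\in\cA(h)}v_t(s,a)\,x(h_a)+\sum_{a\in\cA(h)}
\begin{cases}\sum_{s'}P_t(s,a,s')\,u(h_a,s')&\text{if }t<T,\\ -y(h_a)&\text{if }t=T,\end{cases}
\end{equation}
\begin{equation}\label{eq:ic2}
\sum_sP_0(s)\,u(\emptyset,s)\le\sum_{z\in\cZ}P(z)\big(V(z)x(z)-y(z)\big).
\end{equation}
{\bf IR constraints}, for $z\in\cZ$:
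\begin{equation}\label{eq:ir}
y(z)\le V(z)\,x(z).
\end{equation}
\end{framed}
\caption{The constraints for one agent, adapted from \cite{zc}. The index $i$ is omitted.}
\label{fig:lp}
\end{figure}

\paragraph{The linear program.}
In Figure~\ref{fig:lp}, $y(z)$ is the total payment after $z$, scaled by $x(z)$. The variable $u(h,s)$ bounds the scaled onward utility of an agent who has reported $h$ and is really in state $s$. Let $\cK$ be the set of profiles $(x,y)$ that satisfy every agent's constraints for some $u$, and let
\[
\rev(y)=\sum_i\sum_{z\in\cZ_i}P_i(z)y_i(z).
\]
The description of $\cK$ has size $\poly(N,L)$ and does not couple the agents.

Two flows that ignore reports will be useful. The flow $e_i$ always gives $\bot$, and the flow $f_i$ gives a uniformly random row of $\cF_i$. With zero payments, both satisfy agent $i$'s constraints. Since $|\cF_i|\le N$, we have $f_i(h)\ge1/N$ for every $h\in\cH_i$.

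\begin{lemma}\label{lem:lp}
Suppose $(x,y)\in\cK$, all entries of $x$ are positive, and a policy has flow profile $x$. Then that policy, with a final payment of $y_i(z)/x_i(z)$ after history $z$, is IC and IR and has revenue $\rev(y)$. Moreover,
\[
\OPT=\max\{\rev(y):(x,y)\in\cK,\ x\in\cQ\}.
\]
\end{lemma}

\paragraph{Phantom agents.}
The remaining difficulty is the constraint $x\in\cQ$. Maximizing $\langle w,x\rangle$ over $\cQ$ is a planning problem with rewards $w_i(z)/P_i(z)$. These rewards can be exponentially large, and sampling would miss the histories that carry them. We therefore plan in an environment where each agent is, with small probability, a phantom who aims for a uniformly random history. This bounds the rewards and barely changes anyone else's flow.

\begin{lemma}\label{lem:phantom}
Given $w$ and $\gamma\in(0,1)$, an $\alpha$-planner with $1/\delta=\poly(N,1/\gamma)$ yields a policy whose flow profile $q$ satisfies
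\[
\langle w,q-e\rangle\ge\alpha\max_{x\in\cQ}\langle w,x-e\rangle-\gamma\|w\|.
\]
\end{lemma}

\paragraph{Matching the program to a policy.}
Given a revenue target $\tau$, the following procedure asks the planner to make up the accumulated shortfall $w$, while the program moves away from it. This is an instance of Blackwell's approachability method \cite{blackwell}.

\begin{framed}
\noindent{\bf Procedure} $\mathsf{Match}(\tau)$. Set $w^0=0$ and $M=\lceil N/\gamma^2\rceil$. For $j=0,\dots,M-1$:
\begin{enumerate}
\item Find $(x^j,y^j)\in\cK$ that minimizes $\langle w^j,x^j\rangle$ subject to $\rev(y^j)\ge\tau$.
\item Apply Lemma~\ref{lem:phantom} to $w^j$, obtaining a policy $\pi^j$ with flow profile $q^j$.
\item By simulation, find $\hat q^j$ with entries in $[0,1]$ and $\|\hat q^j-q^j\|\le\gamma$.
\item Set $w^{j+1}=w^j+\alpha x^j+(1-\alpha)e-\hat q^j$.
\end{enumerate}
Accept if $\|w^M\|\le3\gamma M$. Return the average $(\bar x,\bar y)$ of the points $(\alpha x^j+(1-\alpha)e,\ \alpha y^j)$, and the uniform mixture $\bar\pi$ of the policies $\pi^j$.
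\end{framed}

\begin{lemma}\label{lem:match}
Suppose all estimates in step 3 are accurate. If $\tau\le\OPT$, the procedure accepts. Whenever it accepts, $(\bar x,\bar y)\in\cK$, $\rev(\bar y)\ge\alpha\tau$, and the flow profile $\bar q$ of $\bar\pi$ satisfies $\|\bar x-\bar q\|\le4\gamma$.
\end{lemma}

\paragraph{Cancelling the error.}
Running $\bar\pi$ is not enough. Values may be exponentially larger than $\OPT$, so a small error in the flows can create a large incentive to lie. Withholding outcomes does not help either, because the error may be a broken promise of a later outcome. Instead, let
\[
\gamma=\frac{\eps}{8nN^2},\qquad C=\frac{n(1-\eps)}{\eps},\qquad g_i=f_i+C(\bar x_i-\bar q_i).
\]
The flow constraints are affine and $f_i$ is bounded away from zero, so $g_i$ is a flow. The final policy makes one secret random choice at the start. With probability $1-\eps$ it runs $\bar\pi$. Otherwise it picks a uniformly random agent $i$ and serves her alone according to $g_i$. Her overall flow is
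\begin{equation}\label{eq:cancel}
x_i=(1-\eps)\bar q_i+\tfrac{\eps}{n}g_i+\big(\eps-\tfrac\eps n\big)e_i
=(1-\eps)\bar x_i+\tfrac\eps nf_i+\big(\eps-\tfrac\eps n\big)e_i .
\end{equation}
The unknown $\bar q_i$ has disappeared. We cannot compute $g_i$, but we can sample from it exactly using simulations of $\bar\pi$.

\begin{lemma}\label{lem:repair}
Suppose $(\bar x,\bar y)\in\cK$ and $\|\bar x-\bar q\|\le4\gamma$. The final policy, with payments $(1-\eps)\bar y_i(z)/x_i(z)$, is IC and IR and has revenue $(1-\eps)\rev(\bar y)$. It can be executed with polynomial expected overhead and an expected $\poly(N,1/\eps)$ simulations of $\bar\pi$.
\end{lemma}

\paragraph{The reduction and the approximation scheme.}
Searching over $\tau$ gives the general reduction.

\begin{theorem}\label{thm:reduction}
Given the sets $\cH_i$, an $\alpha$-planner, and $\eps,\beta\in(0,1)$, one can compute, with probability at least $1-\beta$, an IC and IR mechanism with revenue at least $(1-\eps)\alpha\OPT$. Computing the mechanism and running it take an expected $\poly(N,L,1/\eps,\log(1/\beta))$ steps and planner runs. Each planner run has $1/\delta=\poly(N,1/\eps)$.
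\end{theorem}

The joint state space is exponentially large, but a planner only needs to sample from it.

\begin{lemma}\label{lem:planner}
Environments of width $D$ have a $1$-planner with expected running time $(TD)^{O(T)}$ times a polynomial in $1/\delta$ and the size of the planning problem.
\end{lemma}

\begin{theorem}\label{thm:main}
In an environment of width $D$, one can compute, with probability at least $1-\beta$, an IC and IR mechanism with revenue at least $(1-\eps)\OPT$. Computing it and running it take expected time
\[
(T\,|\cS|\,D)^{O(T)}\cdot\poly(n,L,1/\eps,\log(1/\beta)).
\]
In particular, for fixed $T$ this is a fully polynomial randomized approximation scheme for one-unit sequential auctions with any number of bidders.
\end{theorem}

\subsection{Customizing the Algorithm}

The search and the cancellation use only that $\cK$ is an explicit polyhedron, that the objective is linear and bounded above on it, and that $e_i$ and $f_i$ with zero payments are feasible and have nonnegative objective value. This allows several variations.
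\begin{itemize}
\item {\bf Other objectives}: one may add $\sum_{i,z}P_i(z)W_i(z)x_i(z)$ to the revenue, for any $W_i\ge0$. Welfare corresponds to $W_i=V_i$.
\item {\bf Budgets, or no money}: the constraints $0\le y_i(z)\le B_i\,x_i(z)$ keep agent $i$'s total payment in $[0,B_i]$. Taking $B_i=0$ gives exactly IC mechanisms without payments.
\item {\bf Per-period IR}: as in \cite{adh}, one may charge the reported value in each period and refund $V_i(z)-y_i(z)/x_i(z)\ge0$ at the end. These charges tell the agent nothing new.
\end{itemize}

The horizon may also be long if no agent stays long. Say that agents have {\em lifetime} $W$ if each has a known window of at most $W$ consecutive periods, outside of which her state is a fixed dummy and her outcome is $\bot$.

\begin{corollary}\label{cor:life}
Suppose $\cF$ constrains each period separately and has width $D$. For fixed lifetime $W$ and fixed $\eps$, the guarantee of Theorem~\ref{thm:main} is achievable in expected time $\poly(n,T,D,L,\log(1/\beta))$.
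\end{corollary}

\section{The Case of Sequential Auctions: an Algorithm for Long Horizons}
\label{sec:long}

In an auction, $N$ grows exponentially with $T$ because a bidder can condition on her past wins. We obtain a smaller relaxation by hiding those wins from her.

\paragraph{Sealed contracts.}
A {\em sealed contract} for a bidder gives a winning probability $\xi(h)\in[0,1]$ for each nonempty prefix $h$, and a refund $\psi(z)\ge0$ for each trajectory $z$. She pays her reported value for each win. If her trajectory is $z$ and she reports $r$, her utility is
\begin{equation}\label{eq:sealed}
U(z,r)=\sum_t\big(v(z_{\le t})-v(r_{\le t})\big)\,\xi(r_{\le t})+\psi(r).
\end{equation}
We require that truth maximize $\E\,U$ among strategies that use only her own states so far. The revenue of the contract is $\E[\sum_tv(z_{\le t})\xi(z_{\le t})-\psi(z)]$.

\begin{lemma}\label{lem:sealed}
Sealed contracts are described by a linear system of polynomial size. Every IC and IR auction induces sealed contracts with the same total revenue, in which $\xi_i(h)$ is bidder $i$'s probability of winning in period $|h|$ given $h$.
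\end{lemma}

\paragraph{The auction.}
Following the ex-ante relaxation of Alaei \cite{alaei}, compute sealed contracts of maximum total revenue subject to $\sum_i\E\,\xi_i(z_{i,\le t})\le k$ for every $t$. Rationing a period when it turns out to be crowded would destroy incentives. We would like to serve a bidder only if no period is ever crowded, and we can imitate this by sampling the future. For a parameter $c>1$, let $E_i$ be the event that
\[
\sum_{j\ne i}\xi_j(z_{j,\le t})\le ck-1\qquad\text{for all }t\le T.
\]
In period $t$, for each bidder $i$, extend the other bidders' reported prefixes to full trajectories by fresh samples from their conditional distributions. Let $I_{i,t}$ indicate whether $E_i$ holds for these trajectories. Bidder $i$ wins with probability $I_{i,t}\,\xi_i(r_{i,\le t})/c$ and pays her reported value if she wins. At the end she is refunded $I_{i,T}\,\psi_i(r_i)/c$.

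\begin{theorem}\label{thm:long}
This auction is feasible, IC and IR, and can be computed and run in expected polynomial time. It remains IC if all reports are made public. For $T\ge3$ and a suitable $c$, its revenue is $\Omega(\log\log T/\log T)\cdot\OPT$. If $\eps\le1/2$ and $k\ge3\eps^{-2}\ln(T/\eps)$, then for $c=1+2\eps$ its revenue is at least $(1-3\eps)\OPT$.
\end{theorem}

For fixed $T$, Theorem~\ref{thm:main} handles the remaining values of $k$. So $k$-unit sequential auctions with a fixed horizon have a randomized polynomial-time approximation scheme even when $k$ is part of the input.

\section{Infeasibility of Exact Solutions beyond Two Periods}
\label{sec:exact}

With two periods, the daily use of Border's theorem does work. A bidder learns about her rivals only before the last period, and that period can be made truthful whatever she knows.

\begin{theorem}\label{thm:two}
An optimal one-unit sequential auction with two periods and any number of bidders can be computed in polynomial time.
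\end{theorem}

With one more period, the seller must weigh the revenue from a sale against the information it reveals.

\begin{theorem}\label{thm:three}
Computing $\OPT$ is $\mathsf{\#P}$-hard for one-unit sequential auctions with three periods, even when every bidder has at most three trajectories.
\end{theorem}

The vertices of $\cQ$ have polynomial encoding length when $T=3$. So a polynomial-time separation algorithm for $\cQ$ would compute $\OPT$, by Lemma~\ref{lem:lp} and the ellipsoid method \cite{gls}. By Theorem~\ref{thm:three}, none exists unless $\mathsf{P}=\mathsf{P}^{\mathsf{\#P}}$.

\section{Conclusion}

For independent agents, dynamic revenue maximization reduces to planning, at a cost polynomial in the number of individual histories. This gives an approximation scheme for every fixed horizon. Under standard assumptions, the scheme can be neither made exact nor extended to all horizons.

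Two questions remain. For long sequential auctions, there is a gap between our constant-factor hardness and our $O(\log T/\log\log T)$-approximation. Also, Theorem~\ref{thm:main} keeps reports private, and we do not know an approximation scheme for the best mechanism that publishes them.

\appendix

\section{Omitted Proofs from Section~\ref{sec:general}}

\subsection{The Hardness Result}

Both hardness proofs use the following family of one-unit auctions. There are two kinds of bidders. A {\em sponsor} has value $0$ or $3$ in each period, and a period is {\em free} if all sponsors have value $0$ in it. Some initial periods are called {\em early}. Each of $m$ {\em clients} has known values in $[0,1]$ in the early periods, and has two consecutive later periods of her own. Her state is trivial until the first of these, when she learns whether her values for the two are $(1,2)$ or $(2,1)$, with equal probability. Her other values are $0$.

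Let $G_{i,1}$ and $G_{i,2}$ be the events that client $i$'s two periods are free. We require all these events to have the same probability $p$. Given a policy, let $Y$ be the clients' total value from free early periods, and let $B_i$ be the event that client $i$ wins in a free early period. Define
\[
\Gamma=3\,\E[\text{number of periods that are not free}]+3pm+\E Y-\sum_i\big|\Pr[B_i\cap G_{i,1}]-\Pr[B_i\cap G_{i,2}]\big|.
\]

\begin{lemma}\label{lem:gadget}
Every IC and IR mechanism has revenue at most its value of $\Gamma$. Conversely, consider a rule that assigns free early items to clients based on the sponsors' reports so far, such that each client gets either nothing or one fixed set of items. Then some IC and IR mechanism has revenue equal to this rule's $\Gamma$.
\end{lemma}

\begin{proof}
Call an item {\em diverted} if a client receives it in a period that is not free. By IR, the sponsors pay at most $3$ for each period that is neither free nor diverted.

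Fix a client and drop her index. Let $B'$ be the event that she wins any early item, and let $J$ be either $B'$ or its complement. She knows whether $J$ occurred before she reports her type, which is $a=(1,2)$ or $b=(2,1)$. Her type is independent of $(J,G_1,G_2)$. For each type $\theta$ and each $l\in\{1,2\}$, define
\[
x_{\theta l}=\Pr[J\text{ and she wins her $l$-th period}\mid\theta],\qquad
u_\theta=\E[\one_J\cdot\text{utility}\mid\theta],\qquad \mu_l=\Pr[J\cap G_l].
\]
IR gives $u_a\ge0$. Type $b$ may report $a$ on the event $J$, so IC gives $u_b\ge u_a+x_{a1}-x_{a2}$. Hence, on $J$, her expected payment minus her expected early value is
\[
\tfrac12\big(x_{a1}+2x_{a2}+2x_{b1}+x_{b2}-u_a-u_b\big)\le\tfrac12\big(3x_{a2}+2x_{b1}+x_{b2}\big)\le\mu_1+2\mu_2+3d_J,
\]
where $d_J$ is the expectation of $\one_J$ times the number of items diverted to her in her own two periods. By symmetry, $\mu_1+2\mu_2$ can be replaced by
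\[
\Phi_J=\min(\mu_1+2\mu_2,\ 2\mu_1+\mu_2)=\mu_1+\mu_2+\min(\mu_1,\mu_2).
\]
Since $\Pr[G_1]=\Pr[G_2]=p$, summing over the two choices of $J$ gives
\[
\sum_J\Phi_J=3p-\big|\Pr[B'\cap G_1]-\Pr[B'\cap G_2]\big|.
\]
Replacing $B'$ by $B$ changes this by at most $\Pr[B'\setminus B]$, which is at most the expected number of early items diverted to her. Each such item also adds at most $1$ to her early value. So every diverted item adds at most $3$ to our bound for the clients and removes $3$ from our bound for the sponsors. This proves the upper bound.

For the converse, sell each item that is not free at price $3$ to a sponsor who reports value $3$. Sponsors get utility $0$ from the truth and cannot get more. Assign the free early items by the rule, charging their known values. Give each client the item in each of her own periods whenever it is free. On the event $J$, if she reported $\theta$, charge her the fraction $\Phi_J/(\theta\cdot\mu)\le1$ of her reported value for each of these items, reading $0/0$ as $0$. This is IR. When she reports, she knows only which $J$ occurred, and both reports give the same allocation and the same expected payment. So the mechanism is IC. Here $B'=B$, and the revenue is $\Gamma$.
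\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apx}]
For some constant greater than $1$, it is $\mathsf{NP}$-hard to approximate the minimum vertex cover size $\kappa$ of a cubic graph within that constant \cite{ak}. Given a cubic graph with $m$ vertices, create a client for each vertex and an early period for each of the $3m/2$ edges. A client has value $1$ for her incident edges and $0$ for the others. There is one sponsor, who tosses a fair coin. On heads, the sponsor has value $3$ in all early periods and in each client's first period. On tails, the sponsor has value $3$ in each client's second period. Thus $p=1/2$, and the expected number of periods that are not free is $7m/4$.

Let $X$ be the set of clients who win an early item. Each event $B_i$ implies tails, so
\[
\Gamma\le\tfrac{27}{4}m+\tfrac12\,\E\big[(\text{number of edges covered by }X)-|X|\ \big|\ \text{tails}\big].
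\]
Adding one endpoint of each uncovered edge to $X$ gives a vertex cover. So the quantity in the expectation is at most $3m/2-\kappa$. Equality holds throughout if, on tails, each edge goes to a fixed endpoint in a minimum cover. By Lemma~\ref{lem:gadget}, $\OPT=(15m-\kappa)/2$. Since $\kappa\ge m/2$, an estimate of $\OPT$ with relative error $\eps_0$ gives an estimate of $\kappa$ with relative error at most $30\eps_0$.
\end{proof}

\subsection{The Algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:lp}]
Fix a mechanism and an agent, with the others truthful. Let $\omega$ consist of the mechanism's coins and the other agents' transition randomness. Given $\omega$, her outcomes and payments are functions of her reports so far. Let $\Omega(z)$ be the set of $\omega$ for which the reports in $z$ produce the outcomes in $z$. Then $x(z)=\Pr[\Omega(z)]$. Let $y(z)$ be the expectation of $\one_{\Omega(z)}$ times her total payment under those reports.

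Consider a pure strategy $\sigma$ that uses her states and outcomes. Call a state sequence $\vec s$ and a history $z\in\cZ$ {\em consistent} if $\sigma$, on seeing $\vec s$ and the outcomes in $z$, makes the reports in $z$. Let $P(\vec s\mid z)$ and $V(\vec s\mid z)$ be the probability and the total value of $\vec s$ under the outcomes in $z$. Her own transition randomness is independent of $\omega$, so her expected utility is
\begin{equation}\label{eq:util}
\sum_{(\vec s,z)\text{ consistent}}P(\vec s\mid z)\big(V(\vec s\mid z)\,x(z)-y(z)\big).
\end{equation}
For the truthful strategy this is the right side of \eqref{eq:ic2}.

By \eqref{eq:flow}, summing over the later periods leaves the period-$t$ value in \eqref{eq:util} weighted by the flow into the length-$t$ prefix. Backward induction therefore shows that the maximum of \eqref{eq:util} over $\sigma$ is $\sum_sP_0(s)u^*(\emptyset,s)$, where $u^*(h,s)$ is defined recursively as the maximum over $r$ of the right side of \eqref{eq:ic1}. Every solution $u$ of \eqref{eq:ic1} satisfies $u\ge u^*$. Thus \eqref{eq:ic1} and \eqref{eq:ic2} are solvable exactly when no such $\sigma$ beats the truth.

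An IC and IR mechanism is in particular immune to strategies that ignore payments. It satisfies \eqref{eq:ir} because every $z\in\cZ$ has $P(z)>0$. So it gives a point of $\cK$ with $x\in\cQ$ and the same revenue.

Conversely, take $(x,y)$ and a policy as in the statement. Payments come after the last report, so every strategy is a mixture of the strategies $\sigma$ above. The mechanism is therefore IC, it is IR by \eqref{eq:ir}, and its revenue is $\rev(y)$.

Finally, the maximum in the statement is attained, since it is a feasible linear program that is bounded by \eqref{eq:ir}. Serving a uniformly random agent $i$ alone according to $f_i$, for free, gives a feasible point with positive flows. Mixing an optimal point with an arbitrarily small amount of this one shows that the maximum is at most $\OPT$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:phantom}]
We may assume $w\ne0$. Let $\eta=\gamma/(4nN)$, and make each agent a phantom independently with probability $\eta$. A phantom draws $z\in\cZ_i$ uniformly and follows its reports for as long as her history is a prefix of $z$. After that she reports the first element of $\cS(h)$.

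Let $\tilde P_i(h)$ be the probability that this modified agent makes the reports in $h$ when given the outcomes in $h$. It can be computed in polynomial time, and $\tilde P_i(z)\ge\eta/N$ for $z\in\cZ_i$. Ratios of consecutive values of $\tilde P_i$ give the transition probabilities of a planning problem.

For a policy with flow profile $x$, let $\tilde x$ be its flow profile when the other agents are modified. With probability at least $1-n\eta$ none of them is a phantom. So the two profiles differ by at most $n\eta$ in each entry, and
\[
|\langle w,\tilde x-x\rangle|\le n\eta\sqrt N\,\|w\|\le\gamma\|w\|/4 .
\]
By the independence used in \eqref{eq:util}, modified agent $i$ ends at $z$ with probability $\tilde P_i(z)\tilde x_i(z)$. With rewards $w_i(z)/\tilde P_i(z)$, the gain of the policy is therefore $\langle w,\tilde x-e\rangle$.

The total reward has absolute value at most $nN\|w\|_\infty/\eta$. Divide the rewards by this number and run the planner with $\delta=\gamma\eta/(2nN)$. The resulting policy satisfies
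\[
\langle w,\tilde q-e\rangle\ge\alpha\langle w,\tilde x-e\rangle-\gamma\|w\|/2
\]
against every policy. Replacing $\tilde q$ and $\tilde x$ by $q$ and $x$ costs at most another $\gamma\|w\|/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:match}]
Suppose $\tau\le\OPT$. By Lemma~\ref{lem:lp}, some $(x^*,y^*)$ with $x^*\in\cQ$ is feasible in step 1. Let $\Delta^j=w^{j+1}-w^j$. By the choice of $x^j$ and Lemma~\ref{lem:phantom},
\[
\langle w^j,\Delta^j\rangle\le\alpha\langle w^j,x^*-e\rangle-\langle w^j,q^j-e\rangle+\gamma\|w^j\|\le2\gamma\|w^j\|.
\]
The entries of $\Delta^j$ lie in $[-1,1]$, so $\|w^{j+1}\|^2\le(\|w^j\|+2\gamma)^2+N$. By induction, $\|w^j\|\le2\gamma j+\sqrt{Nj}$. For $j=M$ this is at most $3\gamma M$, so the procedure accepts.

For the second claim, $(\bar x,\bar y)$ is a convex combination of the points $(x^j,y^j)$ and $(e,0)$. So it lies in $\cK$, and its revenue is at least $\alpha\tau$. Also $\bar x-\bar q=w^M/M+\frac1M\sum_j(\hat q^j-q^j)$, which has norm at most $4\gamma$.
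\end{proof}

The next proof uses the following Bernoulli factory.

\begin{fact}[Huber \cite{huber}]\label{fact:huber}
Given $\zeta>0$ and independent flips of a coin of unknown bias $p$ with $2p\le1-\zeta$, one can flip a coin of bias exactly $2p$, using an expected $O(1/\zeta)$ flips and polynomial overhead.
\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:repair}]
Fix $h\in\cH_i$ and a way of reporting after $h$. By \eqref{eq:flow}, the value of any flow at $h$ is the sum of its values over the resulting set of at most $N$ complete histories. Hence
\[
C\,|\bar x_i(h)-\bar q_i(h)|\le\frac n\eps\cdot4\gamma N=\frac1{2N},
\]
and $g_i(h)\ge1/(2N)$. The equations in \eqref{eq:flow} hold for $g_i$ because it is an affine combination of flows. So $g_i$ is a flow. Serving one agent alone is feasible because $\cF$ is downward closed.

By \eqref{eq:cancel}, $(x_i,(1-\eps)\bar y_i)$ is a convex combination of $(\bar x_i,\bar y_i)$, $(f_i,0)$ and $(e_i,0)$. The entries of $x_i$ are positive and known exactly. Lemma~\ref{lem:lp} now gives IC, IR and the revenue.

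It remains to sample from $g_i$. One fresh simulation of $\bar\pi$, in which agent $i$ makes the reports in $h$ and the other agents are simulated, is a coin of bias $\bar q_i(h)$. Let $B=1+C$ and $b=f_i(h)+C\bar x_i(h)\in[0,B]$. Then
\[
\frac12\Big(1-\frac{g_i(h)}B\Big)=\frac12\Big(1-\frac bB\Big)+\frac12\cdot\frac CB\cdot\bar q_i(h).
\]
A coin with the bias on the right needs only coins of known bias and at most one simulation. Double its bias using Fact~\ref{fact:huber} with $\zeta=1/(2NB)$, and swap heads and tails. This gives a coin of bias $g_i(h)/B$.

Now run the Bernoulli race of \cite{dhkn}. After history $h$ and report $r$, pick $a\in\cA(h)$ uniformly and flip the coin for $h+(r,a)$. Output $a$ on heads, and repeat otherwise. The expected number of rounds is at most $2NB$. The probability of outputting $a$ is proportional to $g_i(h+(r,a))$, so it equals $g_i(h+(r,a))/g_i(h)$, as required.
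\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Compute a point $(x,y)$ of $\cK$ with maximum revenue $\tau_0$. Serving a uniformly random agent alone realizes the profile $x/n+(1-1/n)e$. So Lemma~\ref{lem:lp} gives $\tau_0/n\le\OPT\le\tau_0$. If $\tau_0=0$, always choose $\bot$.

Otherwise, run $\mathsf{Match}$ on all multiples of $\eps\tau_0/n$ in $[0,\tau_0]$. By Hoeffding's inequality, $\poly(N,1/\eps,\log(1/\beta))$ simulations make all estimates accurate with probability at least $1-\beta$. One of the targets lies in $[(1-\eps)\OPT,\OPT]$, and by Lemma~\ref{lem:match} it is accepted. Apply Lemma~\ref{lem:repair} to the largest accepted target. The revenue is at least $(1-\eps)^2\alpha\OPT$, and we rescale $\eps$.

The solutions in step 1 can be chosen with polynomial encoding length independent of the objective. So all vectors $w^j$ have polynomial encoding length.
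\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:planner}]
The planning problem is a tree that alternates between decision nodes, with at most $D$ children, and chance nodes, whose children we can sample. The optimal value at each node lies in $[-1,1]$. We define an estimate $\mathsf{Est}(\nu,j)$ of the value at node $\nu$ with mean squared error at most $4^{-j}$. Let $d=\lceil\log_4D\rceil$.
\begin{itemize}
\item If $j=0$, return $0$. Otherwise, at a leaf, return the reward.
\item At a decision node, return the maximum of $\mathsf{Est}(\nu',j+d)$ over the children $\nu'$. The mean squared error is at most $D\cdot4^{-j-d}\le4^{-j}$.
\item At a chance node, for each $l=1,\dots,j+1$, average $12(j+1)4^{j-l}$ independent copies of $\mathsf{Est}(\nu',l)-\mathsf{Est}(\nu',l-1)$, using a fresh random child $\nu'$ for each copy. Return the sum of these averages.
\end{itemize}
At a chance node the expectation telescopes, so the bias is at most $2^{-j-1}$. Each difference has second moment at most $9\cdot4^{-l}$, so the variance is at most $\frac34\cdot4^{-j}$. The mean squared error is thus at most $4^{-j}$.

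Let $j_0=\lceil\log_2(2T/\delta)\rceil$. In each period the planner moves to the child with the largest $\mathsf{Est}(\nu',j_0+d)$. Its loss is at most twice the largest error, and hence at most $2\cdot2^{-j_0}$ in expectation. The total expected loss is at most $\delta$.

All accuracy indices are below $K=j_0+T(d+1)+1$. Suppose calls with index $l$ at the next period's decision nodes cost at most $A\cdot4^l$. Then a call with index $j$ costs $O(K^2)\,A\,4^j$ at a chance node, and $O(D^2K^2)\,A\,4^j$ at a decision node. So the total number of operations is $4^{j_0}\,O(DK)^{2T}$. Since $K^{2T}\le(2T)!\exp(K)$, this is $(TD)^{O(T)}\poly(1/\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each set $\cA(h)$ can be read off from the joint outcomes available when the other agents have received only $\bot$. So the sets $\cH_i$ can be listed, and $N\le n(T+1)(|\cS|D)^T$. Combine Theorem~\ref{thm:reduction} with Lemma~\ref{lem:planner}.
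\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:life}]
Cut time into blocks of length $\lceil W/\eps\rceil$, with a public, uniformly random offset. For each offset and each block, apply Theorem~\ref{thm:main} to the agents whose windows lie inside the block, dividing the failure probability among these calls. An agent whose window is cut receives $\bot$ and pays nothing. This happens to her with probability at most $\eps$.

Take any IC and IR mechanism, and let $\rho_i$ be its revenue from agent $i$. For a given block, keep only the agents inside it with $\rho_i>0$. Simulate all other agents and all periods outside the block, and collect total payments at the end of the block. The result is feasible, IC and IR. So the optimal revenues of the blocks sum, in expectation, to at least $(1-\eps)\sum_i\max(\rho_i,0)$. Rescaling $\eps$ finishes the proof.
\end{proof}

\section{Omitted Proofs from Section~\ref{sec:long}}

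\begin{proof}[Proof of Lemma~\ref{lem:sealed}]
Introduce a variable $u(h,h')$ for each reported prefix $h$ of length $t-1$ and true prefix $h'$ of length $t$. For each one-step extension $r$ of $h$, require
\[
u(h,h')\ge\big(v(h')-v(r)\big)\xi(r)+
\begin{cases}\E[u(r,z_{\le t+1})\mid z_{\le t}=h']&\text{if }t<T,\\ \psi(r)&\text{if }t=T.\end{cases}
\]
Also require $\E\,u(\emptyset,z_{\le1})\le\E\,\psi(z)$. By backward induction, these constraints are solvable exactly when truth is optimal.

Given an IC and IR auction, define $\xi$ as in the statement, and let $\psi(z)\ge0$ be the bidder's expected utility when she truthfully reports $z$. Reporting $r$ costs her $\sum_tv(r_{\le t})\xi(r_{\le t})-\psi(r)$ in expectation. So a strategy that ignores outcomes and payments has expected utility $\E\,U$ in the auction, and IC makes $(\xi,\psi)$ a sealed contract. The same expression for the payment shows that the revenues agree.
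\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
If $I_{i,t}=1$ for some $i$, then $\sum_j\xi_j(r_{j,\le t})\le ck$. So the winning probabilities always sum to at most $k$, and each is at most $1$. To realize them, lay them out as consecutive half-open intervals starting at $0$, and select the bidders whose intervals meet a uniformly shifted copy of the integers. A truthful bidder's utility is her refund, so the auction is IR.

Let bidder $i$ use any strategy while the others are truthful. Let $\mathcal{G}_t$ be everything that has happened up to and including the reports in period $t$. Given the other bidders' prefixes, their futures are independent of $\mathcal{G}_t$. Hence $\E[I_{i,t}\mid\mathcal{G}_t]=\Pr[E_i\mid\mathcal{G}_t]$. The period-$t$ term of \eqref{eq:sealed} is determined by $\mathcal{G}_t$, and the refund $\psi_i(r_i)$ by $\mathcal{G}_T$. So we may replace each $I_{i,t}$ by $\one_{E_i}$, and her expected utility is
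\[
\tfrac1c\,\E\big[\one_{E_i}\,U(z_i,r_i)\big].
\]
Now condition on the other bidders' full trajectories and on all coins. This fixes $\one_{E_i}$ and leaves the distribution of $z_i$ unchanged. It also makes her reports a function of her own states so far, even if reports are public. By the definition of a sealed contract, the conditional expectation of $U$ is at most $\E\,\psi_i(z_i)$, and truth attains this. So the auction is IC.

The same replacement shows that bidder $i$ pays $\Pr[E_i]/c$ times the revenue of her contract. In an optimal solution each contract has nonnegative revenue, since the zero contract is available. By Lemma~\ref{lem:sealed}, these revenues sum to at least $\OPT$.

Each sum in the definition of $E_i$ has independent terms in $[0,1]$ and mean at most $k$. For $c\ge4$, a Chernoff bound shows that it exceeds $ck-1\ge(c-1)k$ with probability at most $(\exp(1)/(c-1))^{c-1}$. This is at most $1/(2T)$ for some $c=O(\log T/\log\log T)$, and then $\Pr[E_i]\ge1/2$.

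In the second case $k\ge1/\eps$, so $ck-1\ge(1+\eps)k$. The probability for each period is then at most $\exp(-\eps^2k/3)\le\eps/T$. The revenue is at least $\frac{1-\eps}{1+2\eps}\OPT\ge(1-3\eps)\OPT$.
\end{proof}

\section{Omitted Proofs from Section~\ref{sec:exact}}

We use the algorithmic form of Border's theorem for one item and independent bidders with finitely many types.

\begin{fact}[\cite{afhhm,cdw12a}]\label{fact:border}
The polytope of achievable interim winning probabilities has a polynomial-time separation algorithm, and a rule realizing any rational point of it can be found in polynomial time.
\end{fact}

Call the interim winning probability of a type its {\em level}. The rule can be chosen to depend only on levels, and to be monotone in each bidder's own level for every profile of the others. To see this, merge types of equal level and consider the achievable vectors that are nondecreasing in the order of the levels. By ironing \cite{myerson81}, each linear function on this polytope is maximized by giving the item to the highest positive ironed weight, with ties broken by index. These rules are monotone, and any rational point of the polytope can be written as a mixture of them in polynomial time \cite{gls}.

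\begin{proof}[Proof of Theorem~\ref{thm:two}]
Compute sealed contracts of maximum total revenue, subject to each period's winning probabilities being achievable when prefixes are treated as types. This takes polynomial time by Lemma~\ref{lem:sealed} and Fact~\ref{fact:border}, and the value is at least $\OPT$. In period 1, run a rule that realizes the probabilities and charge the winner her reported value. In period 2, run a monotone rule and again charge the winner her reported value. It remains to choose the refunds.

Fix a bidder and her first report. Let $\ell_1<\dots<\ell_m$ be the levels $\xi(z)$ of the trajectories that extend it. In the sealed contract, report $z$ gives second-period utility $(v-v(z))\xi(z)+\psi(z)$, which is a line in the true value $v$. Since truth is optimal, the line of $z$ is highest at $v(z)$. So lines of equal slope coincide. Call the lines $\lambda_1,\dots,\lambda_m$.

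For $j\ge2$, let $\tau_j$ be the point where $\lambda_{j-1}$ and $\lambda_j$ cross. Let $\tau_1$ be the least value among these trajectories of level $\ell_1$, and let $\tau_{m+1}=\infty$. A trajectory of level $\ell_j$ has $\tau_j\le v(z)\le\tau_{j+1}$, so the $\tau_j$ are nondecreasing. With $\ell_0=0$ and $\psi_0=\lambda_1(\tau_1)\ge0$,
\[
\lambda_j(v)=\psi_0+\sum_{l\le j}(\ell_l-\ell_{l-1})(v-\tau_l).
\]
Let $X_j$ be her winning probability at level $\ell_j$ given the others' reports, and let $X_0=0$. Then $X_j$ is nondecreasing in $j$ and has mean $\ell_j$. After a report $z$ of level $\ell_j$, refund
\[
\psi_0+\sum_{l\le j}(X_l-X_{l-1})(v(z)-\tau_l).
\]
This is nonnegative and has mean $\psi(z)$. So the auction is IR and has the revenue of the contracts.

Given the others' reports, a bidder with value $v$ who reports level $\ell_j$ has second-period utility $\psi_0+\sum_{l\le j}(X_l-X_{l-1})(v-\tau_l)$. Whatever those reports are, this is maximized by the largest $j$ with $\tau_j\le v$, or by $j=1$ if there is none. So some best response ignores the first-period outcome. Such strategies have the same expected utility as in the sealed contract, where truth is optimal. Hence the auction is IC.
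\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
We reduce from counting perfect matchings, which is $\mathsf{\#P}$-hard \cite{valiant}. Given a graph with edge set $E$, label its vertices $v$ by the first few primes $q_v$, and let $Q=\prod_vq_v$. We use Lemma~\ref{lem:gadget} with one client. Period 1 is early, and her value in it is $1-\theta$ for a parameter $\theta\in[0,1]$. Her own periods are 2 and 3.

For each edge $uv$ there is a sponsor who has value $0$ in periods 1 and 2, and who sees a fair bit in period 1. If the bit is $0$, the sponsor's last value is $0$. If the bit is $1$, the last value is $0$ with probability $1/(q_uq_v)$, and $3$ otherwise. Given the bits, period 3 is free with probability
\[
Z=\prod_{uv\text{ with bit }1}\frac1{q_uq_v}.
\]
The mean $p=\E Z$ is a product over edges and is easy to compute. One further sponsor has values $(0,0,0)$ with probability $p$, and $(3,3,0)$ otherwise. So each of the client's periods is free with probability $p$.

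The event $B$ that the client wins a free first item implies that period 2 is free. It is decided in period 1, so $\Pr[B\cap G_2]=\E[Z\one_B]$. Therefore
\[
\Gamma=9(1-p)+3p+(1-\theta)\Pr[B]-\E[(1-Z)\one_B]=9-6p+\E[(Z-\theta)\one_B].
\]
The best rule sells her a free first item exactly when $Z>\theta$. By Lemma~\ref{lem:gadget},
\[
\OPT(\theta)=9-6p+p\,\E\max(Z-\theta,0).
\]
Let $\Delta=1/(2Q^2)$. Since $1/Z$ is a positive integer, either $Z=1/Q$ or $|Z-1/Q|\ge\Delta$. Hence
\[
\OPT\big(\tfrac1Q-\Delta\big)-2\,\OPT\big(\tfrac1Q\big)+\OPT\big(\tfrac1Q+\Delta\big)=p\,\Delta\,\Pr[Z=1/Q].
\]
By unique factorization, $Z=1/Q$ exactly when the edges with bit $1$ form a perfect matching. So three optimal revenues determine the number of perfect matchings, which is $2^{|E|}\Pr[Z=1/Q]$.
\end{proof}

\end{document}
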